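\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{thmmain}{Theorem}
\newtheorem*{main-cor}{Corollary}

\begin{document}

\title[Torsion-free solvable groups]{Return probability and growth of actions of torsion-free solvable groups}
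\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated solvable group whose return probability decays no faster than $\exp(-n^{1/3})$ has finite Hirsch length. This establishes a conjecture of Pittet and Saloff-Coste: among torsion-free solvable groups of exponential growth, this decay characterises the groups of finite Pr\"ufer rank. The proof relies on the geometry of finite Schreier graphs whose diameter is comparable to their size.

For the growth of actions we show that there is no such rigidity. A torsion-free solvable group that is not virtually abelian can act faithfully with linear growth, contrary to a conjecture of Le Boudec and Matte Bon. We also determine all sharp Schreier growth gaps of solvable groups.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G=\langle S\rangle$ be a finitely generated solvable group. By a theorem of Kropholler \cite{Kro84}, $G$ has infinite Pr\"ufer rank exactly when it has a subquotient $C_p\wr\Z$. The basic \emph{torsion-free} group of infinite rank is $\Z\wr\Z$, and several asymptotic invariants show it to be strictly larger than $C_p\wr\Z$. One may expect the same of every torsion-free solvable group of infinite rank. This cannot be read off from subquotients, since Le Boudec and Matte Bon constructed such groups with no subquotient $\Z\wr\Z$ \cite{LBMB24}.

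Two conjectures express this expectation, one about random walks and one about the growth of actions. We prove the first and disprove the second.

\subsection*{Return probability}

Let $p_{2n}$ be the probability that the simple random walk on $G$ is at the identity at time $2n$. If $G$ has exponential growth, then $p_{2n}\le\exp(-cn^{1/3})$ \cite{HSC93}. We say that $G$ has \textbf{large return probability} if $p_{2n}\ge\exp(-Cn^{1/3})$ for some $C$ and all $n\ge1$. This holds for $C_p\wr\Z$. It fails for $\Z\wr\Z$, where the decay is $\exp(-n^{1/3}(\log n)^{2/3})$ \cite{PSC02}.

Pittet and Saloff-Coste proved that torsion-free solvable groups of finite rank have large return probability \cite{PSC03}. They conjectured the converse; see the final comments of \cite{LBMB24}. Recall that the \textbf{Hirsch length} $h(G)$ is the sum of the torsion-free ranks of the factors of the derived series of $G$.

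\begin{thmmain}\label{t-return}
A finitely generated solvable group with large return probability has finite Hirsch length. Equivalently, it has a locally finite normal subgroup with quotient of finite Pr\"ufer rank.
\end{thmmain}

Combined with \cite{PSC03}, this gives the conjecture.

\begin{main-cor}
Let $G$ be a finitely generated torsion-free solvable group of exponential growth. The return probability of $G$ decays like $\exp(-n^{1/3})$ if and only if $G$ has finite Pr\"ufer rank.
\end{main-cor}

Jacoboni characterised the metabelian groups with large return probability \cite{Jac19}. Jacoboni and Kropholler obtained the conclusion of Theorem \ref{t-return} for solvable groups that have a Krull dimension \cite{JK20}. In these classes infinite Hirsch length forces a subquotient $\Z\wr\Z$. The content of Theorem \ref{t-return} is the case where there is no such subquotient.

Our argument gives $\limsup n^{-1/3}|\log p_{2n}|=\infty$ when $h(G)=\infty$, without a rate. We do not know whether the upper bound for $\Z\wr\Z$ holds in all torsion-free solvable groups of infinite rank.

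\subsection*{Schreier growth gaps}

The growth of a $G$-set $X$ is $\vol_{G,X}(n)=\max_{x\in X}|B(x,n)|$, where balls are taken in the Schreier graph. Write $f\preccurlyeq g$ if $f(n)\le Cg(Cn)$ for some $C$, and $f\simeq g$ if both $f\preccurlyeq g$ and $g\preccurlyeq f$. Following \cite{LBMB22}, $G$ has a \textbf{Schreier growth gap} $f$ if $\vol_{G,X}\succcurlyeq f$ whenever $X$ is faithful. We call the gap \textbf{sharp} if $\vol_{G,X}\simeq f$ for some faithful $X$.

The sharp gap is $n$ for $C_p\wr\Z$ and $n^2$ for $\Z\wr\Z$. Conjecture 1 of \cite{LBMB22} predicts a gap $n^2$ for all finitely generated torsion-free solvable groups other than the virtually abelian ones. It is proven there for metabelian groups, for linear groups, and for actions with finitely many orbits, among other cases.

\begin{thmmain}\label{t-linear}
There is a $2$-generated solvable group of derived length $3$ which is left-orderable (hence torsion-free), is not virtually abelian, and has a faithful action of growth at most $4n+2$.
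\end{thmmain}

The group is a small variation on those of \cite{LBMB24}, which derive from constructions of Brieussel \cite{Bri15} and Brieussel--Zheng \cite{BZ21}. The new point is that such a group acts with linear growth when its two dihedral generators are placed far apart on each cycle.

The sharp gaps computed in \cite{LBMB22} are all of the form $n^d$, with $d$ an integer, or $\exp(n)$. In fact every conceivable function occurs. Call $f$ \textbf{admissible} if $f$ is non-decreasing, $f(n)\ge n$, and $(f(n)/n)^{1/n}$ is non-increasing for $n\ge1$.

\begin{thmmain}\label{t-inverse}
The following classes of functions coincide up to $\simeq$:
\begin{enumerate}[label=\roman*)]
\item growth functions of faithful actions of infinite finitely generated groups;
\item admissible functions;
\item sharp Schreier growth gaps of infinite $3$-generated solvable groups of derived length $3$.
\end{enumerate}
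If $f$ is admissible and $f(n)/n$ is non-decreasing, the group in iii) can be chosen left-orderable.
\end{thmmain}

For instance $n\log n$, $n^\alpha$ with $\alpha\ge1$ real, and $\exp(n^\beta)$ with $0<\beta\le1$ are sharp gaps of torsion-free solvable groups.

\subsection*{The method: affine actions and thin Schreier graphs}

Using \cite{Kro84,JK20}, we reduce Theorem \ref{t-return} to a statement about irreducible affine actions of $G$ on $\Q^d$, with $d\to\infty$. Large return probability provides a function on the image of $G$, spread over about $e^{O(d)}$ points, that is almost invariant under elements of length $d$. Almost invariance under $d$ independent translations is compatible with this size. To reach a contradiction we perform an unbounded number of these translations at the price of one.

We do so by inserting short elements along a random walk of length $O(d^2)$. A linear version of the evolving sets of Morris and Peres \cite{MP05} shows that such a walk explores every representation of dimension $O(d)$. The main difficulty is that there may be no short translation. In that case we find a Schreier graph of size and diameter both of order $d$. Solvability forces this graph to have a thin neck in the right place, and the successive crossings of the neck give the required independence.

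\subsection*{Guidelines}
Theorem \ref{t-return} is proven in Sections \ref{s-graphs}--\ref{s-affine}. Section \ref{s-gaps} is independent of these, and contains the proofs of Theorems \ref{t-linear} and \ref{t-inverse}.

\section{Preliminaries}

\subsection{Notation}
Until the end of Section \ref{s-affine}, $G$ is a solvable group with a finite symmetric generating set $S$. We write $|g|$ for the word length and $G^{(i)}$ for the derived series. Let
\[\mu=\tfrac12\delta_1+\tfrac1{2|S|}\textstyle\sum_{s\in S}\delta_s,\qquad g_n=s_1\cdots s_n,\]
where the $s_i$ are independent with law $\mu$. We keep this notation in quotients of $G$. Every $G$-set is viewed as a graph, with edges $(y,sy)$.

We work with sequences of objects indexed by a parameter $d\to\infty$, which is omitted from the notation, and we pass to subsequences freely. The symbols $O(\cdot)$ and $o(\cdot)$ and the word ``bounded'' refer to this sequence. The letter $c$ denotes a positive constant independent of $d$, whose value may change.

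Placing disjoint balls along a geodesic shows that if all balls of radius $\rho$ in a finite connected graph $Y$ have at least $v$ points, then
\begin{equation}\label{e-pack}
v\diam(Y)\le(2\rho+1)|Y|.
\end{equation}

\subsection{Results that we use}

\begin{enumerate}[label=(\Alph*)]
\item\label{c-stab} Large return probability does not depend on the choice of a symmetric, finitely supported, generating step distribution. It passes to finitely generated subquotients \cite{PSC00}, and it fails for $\Z\wr\Z$ \cite{PSC02}.
\item\label{c-kro} A finitely generated solvable group of infinite Pr\"ufer rank has a subquotient $C_p\wr\Z$ for some prime $p$ \cite{Kro84}.
\item\label{c-jk} Let $G$ be finitely generated and solvable, with no subquotient $\Z\wr\Z$. If the virtually metabelian quotients of $G$ have bounded Hirsch length, then $h(G)<\infty$ \cite[Corollary B2]{JK20}.
\item\label{c-mal} A solvable group of finite Hirsch length has a locally finite normal subgroup with quotient of finite Pr\"ufer rank. An irreducible solvable subgroup of $\GL_n(\Q)$ has an abelian subgroup of index bounded in terms of $n$. Both results are due to Malcev; see \cite[\S5.2, \S3.1]{LR04}.
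\item\label{c-sup} A primitive irreducible solvable subgroup of $\GL_n(\Q)$ has a normal subgroup of index at most $\exp(C\log^2(2n))$ that is contained in a subfield of $\End(\Q^n)$. Here $C$ is absolute \cite[\S\S19--20]{Sup76}.
\item\label{c-dix} A solvable permutation group of degree $n$ has order at most $24^{n/3}$ \cite{Dix67}.
\end{enumerate}
We also use that finite subgroups of $\GL_n(\Q)$ have order bounded in terms of $n$.

\section{Finite actions of linear diameter}\label{s-graphs}

The goal of this section is Proposition \ref{p-neck}. For the related, and much more general, theory of Cayley graphs of large diameter, see \cite{BT16}.

\begin{lem}\label{l-quotient}
Let $Y$ be finite transitive $G$-sets with $|Y|\to\infty$. There are a quotient $Y\to Y_1$ with fibres of bounded size, and integers $a\to\infty$ and $b$, such that the image $G_1$ of $G$ in $\Sym(Y_1)$ has the following properties.
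\begin{enumerate}[label=\roman*)]
\item $G_1$ has an abelian normal subgroup $A$ with $b$ orbits, each of size $a$.
\item $\log|G_1|=O(b\log^2a)=o(|Y|)$.
\item $A$ is generated by elements of length $O(b\log^2a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $i$ such that the size of the orbits of $G^{(i+1)}$ is bounded and that of the orbits of $G^{(i)}$ tends to infinity. Let $Y_1$ be the set of $G^{(i+1)}$-orbits, and let $A$ be the image of $G^{(i)}$. This gives i).

After choosing an origin, an $A$-orbit becomes an abelian group of order $a$ on which $A$ acts by translations. The stabiliser of this orbit acts on it by affine maps, and there are at most $a^{1+\log_2a}$ of these. Together with \ref{c-dix} this gives ii).

Given a subset of $G_1$, consider the subgroups generated by its conjugates under elements of length at most $j$. They increase strictly with $j$ until they reach the normal closure, which therefore happens for some $j\le\log_2|G_1|$. Applying this to commutators of generators, we see by induction that each term of the derived series of $G_1$ is generated by elements of length $O(\log|G_1|)$.
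\end{proof}

For $x\in\Z/q\Z$, let $|x|$ be its distance to $0$ on the cycle.

\begin{prop}\label{p-circle}
Let $Y$ be transitive $G$-sets with $|Y|=O(d)$ and $\diam Y\ge cd$. There are transitive $G$-sets $Z$ and $\bar Z$, equivariant maps $Z\to Y$ and $Z\to\bar Z$ of bounded degree, an integer $\beta=o(d)$, and a map $f\colon\bar Z\to\Z/q\Z$, such that:
\begin{enumerate}[label=\roman*)]
\item $|f(y)-f(y')|=O(1)$ for adjacent $y,y'\in\bar Z$;
\item $\dist(y,y')=O(\beta)\,(1+|f(y)-f(y')|)$ for all $y,y'\in\bar Z$;
\item every ball of radius $\rho\ge\beta$ in $Z$ has $O(\rho)$ points.
\end{enumerate}
\end{prop}

\begin{proof}
Take $Y_1,A,a,b$ from Lemma \ref{l-quotient}. Balls of radius $\diam Y_1$ in $Y$ map onto $Y_1$, so \eqref{e-pack} gives $\diam Y_1\ge cd$. Fix an $A$-orbit $U$, viewed as an abelian group, and let $H\le G$ be its setwise stabiliser. We write $\bar h$ for the linear part of the affine map of $U$ induced by $h\in H$. Since $H$ has index $b$, it is generated by elements of length at most $2b$.

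\emph{Step 1: $H$ acts by $\pm1$ on a large cyclic subgroup of $U$.}
Let $U_\rho$ be the set of $x\in U$ such that the translation by $x$ is induced by an element of $H$ of length at most $\rho b$. Every ball of radius $(\rho+2)b$ in $Y_1$ contains at least $|U_\rho|$ points of each $A$-orbit. So by \eqref{e-pack} there is an integer $C$ with
\[|U_\rho|\le C\rho\quad\text{for all }\rho\ge1.\]
The group $U$ is generated by $U_\lambda$, for an integer $\lambda$ of order $\log^2a$, and hence by at most $\log_2a$ elements of $U_\lambda$. One of these, say $x$, has order at least $\sqrt a$, since otherwise $a\le C\lambda\sqrt a\log_2a$.

Put $L=6C\lambda$, and let $h\in H$ with $|h|\le2b$. For $1\le n\le\lambda$ we have $\bar h^nx\in U_{5\lambda}$. The $(L+1)^2$ combinations $ix+j\bar h^nx$ with $0\le i,j\le L$ lie in $U_{6\lambda L}$, which has at most $L^2$ elements. As $x$ has order greater than $L$, we obtain a relation
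\[i_nx=j_n\bar h^nx,\qquad 0<|i_n|,|j_n|\le L.\]
Take $n=\lfloor\log_2L\rfloor+1$. Since $i_1^nx=j_1^n\bar h^nx$, the integer $j_ni_1^n-i_nj_1^n$ annihilates $x$. Its absolute value is at most $2L^{n+1}<\sqrt a$, so it is zero. Thus $(i_1/j_1)^n=i_n/j_n$, and $2^n>L$ forces $i_1=\pm j_1$.

For a suitable sign, $\bar hx\mp x$ is therefore an element of $U_{6\lambda}$ of order at most $L$. Let $U'$ be the subgroup generated by these elements as $h$ varies. At most $\log_2a$ of them suffice to generate it, so $|U'|\le L^2\log_2a$. The order of $x'=|U'|x$ tends to infinity, and $\bar hx'=\pm x'$ for all $h\in H$.

\emph{Step 2: a regular cover.}
Let $H_1$ be the group of elements of $H$ that preserve the subset $\langle x'\rangle$ of $U$ and act on it by a translation. Let $H_0\le H_1$ consist of those that act trivially on it. Then $\Theta=H_1/H_0$ is isomorphic to $\langle x'\rangle$, and $H_0$ has index at most $2$ in the stabiliser of the origin of $U$. So $\bar Z=G/H_0$ covers $Y_1$ with degree at most $2$, and $\beta=[G:H_1]=o(d)$. Let $Z$ be an orbit in the fibre product of $Y$ and $\bar Z$ over $Y_1$.

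The group $\Theta$ acts on $\bar Z$ on the right by graph automorphisms, with $\beta$ orbits. Hence every ball of radius $\rho+\beta$ in $\bar Z$ contains a copy of every ball of radius $\rho$. As $\diam\bar Z\ge cd$, \eqref{e-pack} gives iii) for $\bar Z$, and hence for $Z$.

\emph{Step 3: the coordinate.}
Using coset representatives of length less than $\beta$, identify $\bar Z$ with $G/H_1\times\Theta$. Along an edge the second coordinate changes by the class of a Schreier generator of $H_1$, and these generators have length less than $2\beta$. Let $P\subset\Theta$ be the set of their classes. Then
\[\dist((u,\theta),(u',\theta'))\le2\beta\,(1+\dist_P(\theta,\theta')).\]
So the Cayley graph of $(\Theta,P)$ has diameter at least $c|\Theta|$, and $k=|P|$ is bounded by \eqref{e-pack}.

Write $\Theta=\Z^k/\Lambda$. By Minkowski's second theorem, the product of the successive minima of $\Lambda$ is $O(|\Theta|)$. The last one is at least $c|\Theta|$ by the diameter bound. So $\Lambda$ contains $k-1$ independent vectors of bounded norm. Let $\chi\colon\Z^k\to\Z$ be a surjective homomorphism vanishing on them. Its coefficients are bounded. Writing $\chi(\Lambda)=q\Z$, we get a homomorphism $\chi\colon\Theta\to\Z/q\Z$ which is bounded on $P$. Reducing modulo the $k-1$ short vectors shows that $\dist_P(0,\theta)=O(1+|\chi(\theta)|)$. The map $f(u,\theta)=\chi(\theta)$ satisfies i) and ii).
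\end{proof}

\begin{prop}[Thin necks]\label{p-neck}
Let $Y$ be transitive $G$-sets with $|Y|=O(d)$. Let $\Sigma\subset Y$ be non-empty, put $\delta=\dist(\cdot,\Sigma)$, and suppose that $\max\delta\ge cd$. Then there are integers $\rho=o(d)$ and $r\ge cd$, and a connected component $K$ of the subgraph $\{\rho\le\delta\le r\}$, such that $K$ meets $\{\delta=r\}$ and $|K\cap\{\delta=\rho\}|=O(1)$.
\end{prop}

\begin{proof}
Use the notation of Proposition \ref{p-circle}. By path lifting, it is enough to prove the statement for the preimage of $\Sigma$ in $Z$. We may assume that the degree $W$ of $\pi\colon Z\to\bar Z$ is constant. For $y\in\bar Z$, let $M_1(y)\ge\dots\ge M_W(y)$ be the values of $\delta$ on $\pi^{-1}(y)$. Each $M_j$ is $1$-Lipschitz.

Choose $j$ such that $\max M_j\ge cd$, and either $j=W$ or $\max M_{j+1}=o(d)$. Put $\rho_0=0$ in the first case and $\rho_0=1+\max M_{j+1}$ in the second. Every point of $Z$ with $\delta=\rho_0$ lies over $\bar\Sigma=\{M_j\le\rho_0\}$. In particular $\bar\Sigma$ is non-empty.

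Let $y_*$ maximise $M_j$. Its distance to $\bar\Sigma$ is at least $cd$, so $f(y_*)\notin f(\bar\Sigma)$. Let $I$ be the maximal arc of $\Z/q\Z$ that contains $f(y_*)$ and misses $f(\bar\Sigma)$, and let $\Omega$ be the component of $y_*$ in $f^{-1}(I)$. Call a point of $\Omega$ an \emph{exit} if it has a neighbour outside $\Omega$. By i) and ii), the exits lie in two balls of radius $O(\beta)$ centred in $\bar\Sigma$. Their preimages therefore lie in $2W$ balls of radius $O(\beta)$.

After passing to a subsequence, there are integers $\rho_1=o(d)$ and $r\ge cd$ such that each of these $2W$ balls is contained in $\{\delta<\rho_1\}$ or in $\{\delta>r\}$. We may assume that $\rho_1>\max(\rho_0,\beta)$ and $r\le M_j(y_*)$. Since $M_j=o(d)$ at the exits, $M_j$ takes the value $r$ on $\Omega$. Choose $y\in\pi^{-1}(\Omega)$ with $\delta(y)=r$, and let $K_1$ be its component in $\{\rho_1\le\delta\le r\}$.

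No point of $K_1$ lies over an exit, so $K_1\subset\pi^{-1}(\Omega)$. A geodesic from a point of $K_1$ to $\Sigma$ must have left $\pi^{-1}(\Omega)$ when it reaches the level $\rho_0$, so it meets one of the $2W$ balls. By iii), the set $K_1\cap\{\delta\le2\rho_1\}$ thus has $O(\rho_1)$ points. Hence some level $\rho\in[\rho_1,2\rho_1]$ contains $O(1)$ points of $K_1$. Let $K$ be the component of $y$ in $\{\rho\le\delta\le r\}$.
\end{proof}

\section{Random walk estimates}

\subsection{Exploring a representation}

A random walk on a regular graph with $D$ vertices hits any given vertex in time $O(D^2)$. The following lemma extends this to linear representations. Its proof adapts the evolving set process of \cite{MP05} to subspaces.

\begin{lem}\label{l-hit}
Let $E$ be a representation of $G$ of dimension $D$, spanned by the orbit of a vector $v$. For every subspace $X\subset E^*$ and every $n\ge1$,
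\[\E\dim\{\phi\in X:\phi(g_0v)=\dots=\phi(g_nv)=0\}\le\frac{|S|D^2}{n}\dim X.\]
\end{lem}

\begin{proof}
Let $G$ act on $E^*$ on the right, and put $W=v^\perp$. For a subspace $U\subset W$ let
\[q_n(U)=\E\dim\{\phi\in X:\phi g_0,\dots,\phi g_{n-1}\in W,\ \phi g_n\in U\}.\]
Define a Markov chain $(U_n)$ on subspaces, with $U_0=W$, as follows. From $U$, pick $s\in S$ uniformly, and move to $U\cap Us^{-1}$ or to $(U+Us^{-1})\cap W$ with equal probability. Any three subspaces satisfy
\[\dim(X'\cap U)+\dim(X'\cap U')\le\dim(X'\cap U\cap U')+\dim(X'\cap(U+U')).\]
Conditioning on the last step of the walk, we get $q_n(U)\le\E[q_{n-1}(U_1)\mid U_0=U]$. Hence $q_n(W)\le\E\dim(X\cap U_n)\le\P(U_n\ne0)\dim X$.

The only invariant subspace contained in $W$ is $0$. So if $U\ne0$, there is $s\in S$ for which $\kappa=\dim U-\dim(U\cap Us^{-1})$ is at least $1$. Given $s$, the codimension $m$ of $U$ becomes $m+\kappa$, or at least $m-\kappa\ge0$, with equal probability. Therefore
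\[\E(\codim U_{n+1})^2\ge\E(\codim U_n)^2+\P(U_n\ne0)/|S|.\]
Since $\P(U_n\ne0)$ is non-increasing, it is at most $|S|D^2/n$.
\end{proof}

\subsection{Almost invariant vectors}

Let $\Gamma$ be a quotient of $G$, acting on $\ell^2(\Gamma)$ by left translations. Given a unit vector $\psi$, the \textbf{displacement} of $g\in\Gamma$ is $\|g\|=\|g\psi-\psi\|_2$. It satisfies $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$.

\begin{lem}\label{l-psi}
Suppose that $G$ has large return probability. There is $C$ such that for every quotient $\Gamma$ and every $R\ge1$, some finitely supported unit vector $\psi\in\ell^2(\Gamma)$ satisfies
\begin{equation}\label{e-psi}
\|\psi\|_1^2\le e^{CR},\qquad\|\mu*\psi-\psi\|_2\le R^{-2},\qquad\|s\|\le R^{-1}\quad(s\in S).
\end{equation}
\end{lem}

\begin{proof}
There is $C_0$ such that $\|\mu^{*n}\|_2^2\ge\exp(-C_0n^{1/3})$ in every quotient. Put $\eta=1/(8|S|R^2)$, $n=\lceil C_1R^3\rceil$ and $\psi=\mu^{*n}/\|\mu^{*n}\|_2$. The first inequality is clear.

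The operator $\Delta=1-\mu$ has spectrum in $[0,1]$. The spectral measure of $\psi$ gives $[\eta,1]$ mass at most $\exp(-2n\eta+C_0n^{1/3})$. If $C_1$ is large, this is at most $\eta^2$ for all $R\ge1$. Thus $\|\Delta\psi\|_2\le2\eta$, and $\|s\|^2\le4|S|\langle\Delta\psi,\psi\rangle\le R^{-2}$.
\end{proof}

\begin{lem}\label{l-insert}
Assume \eqref{e-psi}. Let $u_0,\dots,u_\tau$ be random elements of $\Gamma$ with $\sum|u_n|\le L$, such that each $s_{n+1}$ is independent of $(s_1,\dots,s_n,u_0,\dots,u_n)$. Then $w=\prod_{n=0}^\tau g_nu_ng_n^{-1}$ satisfies
\[(\E\|w\|^2)^{1/2}\le2\sqrt\tau/R+2\tau/R^2+L/R.\]
In particular this is $O(d/R)$ if $\tau=O(d^2)$, $L=O(d)$ and $R\ge d$.
\end{lem}

\begin{proof}
We have $w=w_\tau g_\tau^{-1}$, where $w_n=u_0s_1u_1\cdots s_nu_n$. Expand $w_\tau\psi-\psi$ as a telescoping sum. The factors $u_n$ contribute at most $L/R$ in total. The factor $s_n$ contributes
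\[w_{n-1}(s_n\psi-\mu*\psi)+w_{n-1}(\mu*\psi-\psi).\]
The first terms are martingale differences with second moment at most $R^{-2}$, and the second have norm at most $R^{-2}$. So $(\E\|w_\tau\|^2)^{1/2}\le\sqrt\tau/R+\tau/R^2+L/R$. The same bound with $L=0$ holds for $g_\tau$.
\end{proof}

Given elements $(z_j)$ and a finite set $J$ of indices, we write $w_J(\eps)=\prod_{j\in J}z_j^{\eps_j}$, with the factors in increasing order of $j$. For $\eps$ uniform in $\{0,1\}^J$ this is a \textbf{random subproduct}. If some $z_j$ with $j\in J$ lies outside a given subgroup, then so does $w_J$ with probability at least $1/2$ \cite{BLS97}. Indeed, take the last such $j$ and condition on the other exponents.

\begin{lem}\label{l-group}
Assume \eqref{e-psi} with $R\ge d$, and let $k=o(d)$ and $\tau=O(d^2)$. Consider a rule, depending only on the past and present of the walk, that selects times $n_1<n_2<\dots\le\tau$ and elements $u_j$ of length at most $d/k$. Put $z_j=g_{n_j}u_jg_{n_j}^{-1}$. Suppose that with probability at least $c$, at least $cd$ times are selected.

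Then for some trajectory there are $m\ge cd/k$ disjoint sets $J_1,\dots,J_m$ of $k$ indices each, such that $(\E_\eps\|w_{J_i}(\eps)\|^2)^{1/2}=O(d/R)$ for all $i$.
\end{lem}

\begin{proof}
Cut the first $cd$ indices into consecutive sets of size $k$, discarding the remainder. Lemma \ref{l-insert} applies to each of the corresponding random subproducts, undefined factors being omitted. So there is a trajectory with at least $cd$ selected times on which the average of $\E_\eps\|w_J\|^2$ over these sets is $O(d^2/R^2)$. For at least half of the sets, this quantity is at most twice the average.
\end{proof}

\subsection{Triangular systems}

Let $V$ be a $\Q$-vector space. Let $\Gamma\le\Aff(V)$ be countable, with translation subgroup $\mathcal T\subset V$.

\begin{defin}
A \textbf{triangular system of size $(m,k)$} consists of disjoint finite sets $J_1,\dots,J_m\subset\N$, maps $X_i\colon\{0,1\}^{J_i}\to\mathcal T$, and forms $\phi_j\in V^*$ for $j\in\bigcup J_i$, such that:
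\begin{enumerate}[label=\roman*)]
\item for all $i$ and $j$, the value $\phi_j(X_i(\eps))$ does not depend on the $\eps_l$ with $l<j$;
\item each $J_i$ contains $k$ indices $j$ such that changing $\eps_j$ always changes $\phi_j(X_i(\eps))$.
\end{enumerate}
\end{defin}

\begin{lem}\label{l-triangular}
Let $\psi\in\ell^2(\Gamma)$ be a finitely supported unit vector. If a triangular system of size $(m,k)$ with $k\ge16$ satisfies $\E\|X_i\|^2\le1/4$ for all $i$, then
\[\|\psi\|_1^2\ge2^{-m-1}(\sqrt k/4)^{km/2}.\]
\end{lem}

\begin{proof}
Let $\sigma$ be the spectral measure of $\psi$ on the dual group of $\mathcal T$. Its density with respect to the Haar probability measure is at most $\sum_{\xi\in\mathcal T}|\langle\xi\psi,\psi\rangle|\le\|\psi\|_1^2$. Put $\hat X_i(\theta)=\E\,\theta(X_i)$. Then $\int(1-\operatorname{Re}\hat X_i)\,d\sigma\le1/8$, so $\sigma(|\hat X_i|<1/2)\le1/4$. Hence on a set of $\sigma$-measure at least $1/2$, the inequality $|\hat X_i|\ge1/2$ holds for at least half of the indices $i$.

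Fix a set $I$ of at least $m/2$ indices. Let $\Xi$ be the sum of $k$ copies of each $X_i$, $i\in I$, all independent. The Haar measure of the set where $|\hat X_i|\ge1/2$ for all $i\in I$ is at most
\[4^{k|I|}\int\prod_{i\in I}|\hat X_i|^{2k}\le4^{k|I|}\max_x\P(\Xi=x).\]

Reveal the variables $\eps_j$, in all copies, in decreasing order of $j$. By i), $\phi_j(\Xi)$ is known once the index $j$ has been revealed. Suppose that $j$ is as in ii), and condition on the larger indices. Then $\ph_j(\Xi)$ is a constant plus a sum of $k$ independent variables, each uniform on two distinct values. By the Erd\H{o}s--Littlewood--Offord inequality \cite{Erd45}, its atoms have mass at most $k^{-1/2}$. There are $k|I|$ such indices, so $\P(\Xi=x)\le k^{-k|I|/2}$.

Summing over $I$ gives $1/2\le\|\psi\|_1^2\,2^m(4/\sqrt k)^{km/2}$.
\end{proof}

\section{Solvable groups with large return probability}\label{s-affine}

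\subsection{Irreducible affine actions}

The linear part of an affine map, or of an affine group, is denoted by a bar. Theorem \ref{t-return} will be deduced from the following result.

\begin{thm}\label{t-affine}
Let $G$ be a finitely generated solvable group. Suppose that $G$ has a sequence of quotients $\Gamma\le\Aff(V)$, where $V$ is a $\Q$-vector space of dimension $d\to\infty$, such that:
\begin{enumerate}[label=\roman*)]
\item $\bar\Gamma$ is irreducible, and $\Gamma$ contains a non-trivial translation;
\item $\Gamma$ contains an element $z\ne1$ of bounded length whose normal closure has finite linear part.
\end{enumerate}
Then $G$ does not have large return probability.
\end{thm}

We argue by contradiction, so that Lemma \ref{l-psi} provides a vector $\psi$ for every $R\ge d$. It is enough to find $k\to\infty$ for which the following holds.

\medskip
\noindent$(*)$ \emph{For every $R\ge d$ there is a triangular system of size $(m,\lfloor ck\rfloor)$, with $m\ge cd/k$ and $(\E\|X_i\|^2)^{1/2}=O(d/R)$ for all $i$. The constants do not depend on $R$.}
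\medskip

Indeed, take for $R$ a large constant multiple of $d$. Then Lemma \ref{l-triangular} gives $\log\|\psi\|_1\ge cd\log k$, which contradicts \eqref{e-psi}.

We first improve the element $z$. If there is $g$ with $|g|=o(d)$ and $[z,gzg^{-1}]\ne1$, replace $z$ by this commutator. Each replacement moves $z$ down the derived series, so the process stops. We may thus assume that $z\ne1$, that its normal closure $N$ has finite linear part, and that
\begin{equation}\label{e-lamp}
|z|=o(d),\qquad[z,gzg^{-1}]=1\ \text{ whenever }|g|\le cd.
\end{equation}

\begin{lem}
If $z$ is a translation, then $(*)$ holds.
\end{lem}

\begin{proof}
Choose $k\to\infty$ with $k|z|=o(d)$. Select the times $n$ at which $g_nzg_n^{-1}$ is not in the linear span of its predecessors, and take $u_j=z$. By Lemma \ref{l-hit} with $X=V^*$, with probability at least $1/2$ there are at least $d/2$ such times before $\tau=O(d^2)$. Apply Lemma \ref{l-group}. Put $X_i=w_{J_i}$, and let $(\phi_j)$ be dual to the independent family $(z_j)$.
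\end{proof}

From now on $z$ is not a translation. The translations of $\Gamma$ span $V$, so $z$ fails to commute with one of them. Hence $N$ contains a non-trivial translation, and by irreducibility the translations of $N$ span $V$.

\subsection{Blocks of bounded dimension}

Let $A_j$ be the group generated by the $gzg^{-1}$ with $|g|\le j$. Let $F_j\subset V^*$ be the space of forms fixed by $\bar A_j$. By \eqref{e-lamp}, there is $j_0\ge cd$ such that $A_{j_0+1}$ is abelian.

\begin{lem}\label{l-chain}
We have $F_0\supsetneq F_1\supsetneq\dots\supsetneq F_{j_0}\ne0$.
\end{lem}

\begin{proof}
Suppose that $F_j=0$ for some $j\le j_0$. Then the finite group $\bar A_j$ fixes no non-zero vector. Being abelian, $A_j$ contains no non-trivial translation. So it is finite, and has a unique fixed point $o$. The group $A_{j+1}$ centralises $A_j$, and hence fixes $o$. But for $s\in S$ it contains $sA_js^{-1}$, whose only fixed point is $so$. Thus $\Gamma$ fixes $o$, which is impossible.

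If $F_j=F_{j+1}$, then this proper subspace is $\Gamma$-invariant, and hence zero.
\end{proof}

\begin{lem}\label{l-blocks}
There is a decomposition $V=\bigoplus_yV_y$ into subspaces of bounded dimension $D$, which are permuted by $\bar\Gamma$ and are each preserved by $\bar N$.
\end{lem}

\begin{proof}
As in Lemma \ref{l-quotient}, in a quotient of $\Gamma$ of order $\exp(o(d))$ the groups $A_\lambda$ and $N$ have the same image for some $\lambda=o(d)$.

Choose a system of imprimitivity $V=\bigoplus_{y\in Y}V_y$ such that the stabiliser of $V_y$ acts primitively on it. Put $n=\dim V_y$, and suppose first that $n\to\infty$. By \ref{c-sup} and \ref{c-dix}, $\Gamma$ has a normal subgroup $\Gamma_0$ of index
\[\exp\bigl(O(dn^{-1}\log^2n)\bigr)=\exp(o(d))\]
which preserves each $V_y$ and acts on it through a subfield of $\End(V_y)$. The forms fixed by any subgroup of $\Gamma_0$ make up a sum of some of the $V_y^*$. For $j\ge\lambda$ we have $A_j=A_\lambda(A_j\cap\Gamma_0)$, so $F_j$ takes at most $d/n+1$ values in this range. This contradicts Lemma \ref{l-chain}.

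So $n$ is bounded and $|Y|\to\infty$. Replacing $Y$ by the quotient from Lemma \ref{l-quotient}, and grouping the $V_y$ accordingly, we may assume that $\Gamma$ acts on $Y$ through a group of order $\exp(o(d))$. The orbits of $N$ on $Y$ have a common size $t$, and they are also the orbits of $A_\lambda$. Hence $\dim F_\lambda\le d/t$. But $\dim F_\lambda\ge j_0-\lambda$ by Lemma \ref{l-chain}, so $t$ is bounded. It remains to group the $V_y$ along $N$-orbits.
\end{proof}

Thus $N$ acts affinely on each block $V_y$. The linear part $\bar N_y$ of this action has order at most a constant $B$. The next lemma produces a translation of small displacement that is generic on many prescribed blocks.

\begin{lem}\label{l-translation}
Suppose that $k|z|\le d\le R$. Let $\phi_1,\dots,\phi_k$ be non-zero forms, each belonging to some $V_y^*$. There is a translation $\xi\in\Gamma$ with $\|\xi\|=O(d/R)$ such that, for at least $ck$ indices $j$,
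\begin{equation}\label{e-generic}
\phi_j(\bar h\xi)\ne0\quad\text{for all }h\in N.
\end{equation}
\end{lem}

\begin{proof}
We construct a random $\xi$ with $(\E\|\xi\|^2)^{1/2}=O(d/R)$, such that for each $j$ the condition \eqref{e-generic} holds with probability at least $c$. The lemma then follows from Markov's inequality.

View affine maps of $V_y$ as linear maps of $V_y\oplus\Q$, and let $\mathcal A_y$ be the algebra generated by the action of $N$. Its dimension is at most $\ell=(D+1)^2$. The elements of $N$ that map into a given unital subalgebra of $\mathcal A_y$ form a subgroup.

For each of the at most $k$ blocks $y$ involved, select the times $n$ at which the image of $g_nzg_n^{-1}$ in $\mathcal A_y$ is not in the unital algebra generated by its predecessors. Altogether at most $\ell k$ times are selected. The conjugates of $z$ span a representation of dimension $O(d)$ inside $\End(V\oplus\Q)$. As long as the current algebra is not $\mathcal A_y$, some form on $\mathcal A_y$ vanishes on it but not on all conjugates of $z$. Apply Lemma \ref{l-hit} with $X$ a line, and use the Markov property at most $\ell$ times. We obtain $\tau=O(d^2)$ such that, for each $y$, the elements selected before time $\tau$ generate $\mathcal A_y$ with probability at least $1/2$.

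Let $w_1,\dots,w_\ell$ be random subproducts of all the elements selected before time $\tau$, with independent exponents. By Lemma \ref{l-insert} they satisfy $(\E\|w_i\|^2)^{1/2}=O(d/R)$. For each $y$, they generate $\mathcal A_y$ with probability at least $2^{-\ell-1}$.

In the free group of rank $\ell$, the intersection of all normal subgroups of index at most $B$ has finite index. Fix generators $v_1,\dots,v_q$ of this subgroup. The elements $\xi_i=v_i(w_1,\dots,w_\ell)$ are translations.

We claim that if $w_1,\dots,w_\ell$ generate $\mathcal A_y$, then the $y$-components of the $\xi_i$ span $V_y$. Their span $U$ is invariant under $\langle w_1,\dots,w_\ell\rangle$, and this group acts on $V_y/U$ through a finite group. So it preserves an affine subspace of direction $U$, and then so does $N$. Since the translations of $N$ span $V$, we get $U=V_y$.

Finally put $\xi=\sum m_i\xi_i$, with the $m_i$ independent and uniform in $\{1,\dots,2B\}$. This is a word of bounded length in the $w_i$. On the event of the claim, a non-zero element of $V_y^*$ vanishes at $\xi$ with probability at most $1/(2B)$. As \eqref{e-generic} involves at most $B$ forms, it holds with probability at least $2^{-\ell-2}$.
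\end{proof}

\subsection{Crossing the neck}

\begin{proof}[End of the proof of Theorem \ref{t-affine}]
The space $F_{j_0}$ splits along the blocks. Choose $y$ such that $F=F_{j_0}\cap V_y^*$ is non-zero, and let $Y$ be the $\Gamma$-orbit of the subspace $F$. Each member of $Y$ is the fixed space, in the dual of some block $V_{y'}$, of a subgroup of $\bar N_{y'}$. Hence $|Y|=O(d)$.

Let $\Sigma$ be the set of members of $Y$ that $\bar z$ does not fix pointwise. Then $g\Sigma$ is the corresponding set for $gzg^{-1}$. The set $\Sigma$ is non-empty because $Y$ spans $V^*$, and $\dist(F,\Sigma)>j_0$ by the definition of $F$. Let $\delta,\rho,r,K$ be given by Proposition \ref{p-neck}, and put $\partial=K\cap\{\delta=\rho\}$.

For each $\alpha\in Y$, the sequence $g_n^{-1}\alpha$ is a lazy simple random walk on $Y$. When $\delta(\alpha)>\rho$, say that $\alpha$ is \emph{caught at time $n$} if this walk first reaches the level $\rho$ at time $n$, and does so in $\partial$. At most $|\partial|=O(1)$ points are caught at any one time.

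For $\alpha\in K$, let $u(\alpha)$ be the probability of reaching the level $\rho$ before the level $r$. The function $u$ minimises the Dirichlet energy on $K$ for its boundary values. Comparison with $(r-\delta)/(r-\rho)$ shows that this energy is $O(1/d)$. Now $K$ contains a path $\alpha_0,\dots,\alpha_{r-\rho}$ with $\delta(\alpha_i)=\rho+i$. By the Cauchy--Schwarz inequality, $u(\alpha_i)\ge1/2$ for $1\le i\le cd$.

By Lemma \ref{l-hit} for the permutation representation, there is $\tau=O(d^2)$ such that the walk from any point hits $\Sigma$ before time $\tau$ with probability at least $3/4$. So each of these $cd$ points $\alpha_i$ is caught before time $\tau$ with probability at least $1/4$. The number of times $n\le\tau$ at which some point is caught therefore has expectation at least $cd$. It is at most $|Y|=O(d)$, so it is at least $cd$ with probability at least $c$.

Select these times $n_1<n_2<\cdots$. Let $\Phi_j\in Y$ be a point caught at time $n_j$, and choose $h_j$ with $|h_j|\le\rho$ and $g_{n_j}^{-1}\Phi_j\in h_j\Sigma$, both according to a fixed rule. Put
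\[u_j=h_jzh_j^{-1},\qquad z_j=g_{n_j}u_jg_{n_j}^{-1}.\]
Then $\bar z_j$ does not fix $\Phi_j$ pointwise. For $l<j$ we have $\delta(g_{n_l}^{-1}\Phi_j)>\rho$, so $\bar z_l$ does fix $\Phi_j$ pointwise. We can thus choose $\phi_j\in\Phi_j$ with
\begin{equation}\label{e-tri}
\phi_j\bar z_l=\phi_j\quad(l<j),\qquad\phi_j':=\phi_j\bar z_j-\phi_j\ne0.
\end{equation}

Choose $k\to\infty$ with $k(|z|+2\rho)=o(d)$, and fix a trajectory and sets $J_1,\dots,J_m$ as in Lemma \ref{l-group}. For each $i$, let $\xi_i$ be the translation given by Lemma \ref{l-translation} for the forms $\phi'_j$, $j\in J_i$. Define
\[X_i(\eps)=w_{J_i}(\eps)\,\xi_i\,w_{J_i}(\eps)^{-1}.\]
This is the translation by $\bar w_{J_i}(\eps)\xi_i$, and $(\E\|X_i\|^2)^{1/2}=O(d/R)$.

By \eqref{e-tri}, $\phi_j(X_i(\eps))$ does not depend on the $\eps_l$ with $l<j$. For $j\in J_i$, changing $\eps_j$ changes this value by $\pm\phi'_j(\bar h\xi_i)$, where $h\in N$ is the product of the factors of index greater than $j$. For at least $ck$ indices $j\in J_i$, this quantity never vanishes. So $(*)$ holds.
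\end{proof}

\subsection{Proof of Theorem \ref{t-return}}

Suppose that $G$ has large return probability and that $h(G)=\infty$. By \ref{c-stab}, $G$ has no subquotient $\Z\wr\Z$. Passing to a quotient, we may assume that $G$ has an abelian normal subgroup $M$ such that $Q=G/M$ has finite Hirsch length. By \ref{c-mal}, $Q$ has a locally finite normal subgroup $T$ with $Q/T$ of finite rank. Note that $T$ acts through a finite group on every finite-dimensional $\Q Q$-module.

\begin{lem}\label{l-modules}
The module $M\otimes\Q$ has finite-dimensional irreducible quotients of unbounded dimension on which $T$ acts non-trivially.
\end{lem}

\begin{proof}
A finitely generated metabelian group $L$ with no subquotient $\Z\wr\Z$ has finite Hirsch length. Indeed, $L'\otimes\Q$ is a finitely generated module on which the generators act by commuting, locally algebraic operators. So by \ref{c-jk}, $G$ has quotients of finite but unbounded Hirsch length. Hence $M\otimes\Q$ has finite-dimensional quotients of unbounded dimension.

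Suppose that the lemma fails. By \ref{c-mal}, there is a normal subgroup $Q_1$ of finite index in $Q$ whose image is abelian in all the irreducible quotients under consideration. The normal subgroup $T_0=T\cap Q_1'$ has finite index in $T$, and acts trivially on every finite-dimensional irreducible quotient of $M\otimes\Q$. Any finite-dimensional quotient $W$ splits as $W^{T_0}\oplus[W,T_0]$. The second summand has no irreducible quotient, so it is zero.

Replace $M$ by its image in the product of all such $W$. Then $M$ is torsion-free of infinite rank, and is central in the preimage $\tilde T_0$ of $T_0$. By Schur's theorem, the derived subgroup of $\tilde T_0$ is a torsion group. Factoring out the torsion subgroup of $\tilde T_0$, we obtain a quotient $G_*$ of $G$ with a torsion-free abelian normal subgroup $A$ of infinite rank, such that $G_*/A$ has finite rank.

By \ref{c-kro}, some subgroup $H$ of $G_*$ maps onto $C_p\wr\Z$. The image of $H\cap A$ is a non-trivial normal subgroup, so some $\xi\in H\cap A$ maps to a non-trivial element of the base group. Let $t\in H$ map to a generator of $\Z$. The torsion-free group $\Z[t^{\pm1}]\xi$ maps onto an infinite elementary abelian group, so it has infinite rank. It is therefore a free $\Z[t^{\pm1}]$-module, and $\langle\xi,t\rangle\simeq\Z\wr\Z$. This is a contradiction.
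\end{proof}

Let $V$ run through the modules of Lemma \ref{l-modules}, with $d=\dim V\to\infty$. We have $V^T=0$. Since $T$ is locally finite, we also have $H^n(T,V)=H_n(T,V^*)^*=0$ for $n>0$. Hence $H^2(Q,V)=0$, and the map $M\to V$ extends to a homomorphism $G\to V\rtimes Q$. Its image $\Gamma$ in $\Aff(V)$ satisfies condition i) of Theorem \ref{t-affine}.

By \ref{c-mal}, $\bar\Gamma$ is virtually $\Z^n$ with $n\le h(Q)$. Modulo its maximal finite normal subgroup, it is an extension of $\Z^n$ by a finite subgroup of $\GL_n(\Z)$. So there is a normal subgroup $G_1$ of finite index in $G$, independent of $V$, such that the image of $G_1'$ in $\bar\Gamma$ is finite.

The group $G_1'$ is the normal closure of a fixed finite set. As soon as $d>h(G/G_1')$, some element $z$ of this set is non-trivial in $\Gamma$, because $h(\Gamma)\ge d$. Thus condition ii) holds as well, and Theorem \ref{t-affine} gives a contradiction. The second sentence of Theorem \ref{t-return} follows from \ref{c-mal}. \qed

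\section{Schreier growth gaps}\label{s-gaps}

\subsection{Actions fibred over a cycle}

Let $\Lambda$ be $\Z$ or $\Z/3^m\Z$ with $m\ge1$, and let $D(\Lambda)$ be the group of maps $x\mapsto\pm x+v$. Given $\sigma\colon\Z/N\Z\to D(\Lambda)$, define permutations of $\Z/N\Z\times\Lambda$ by
\[t(i,x)=(i+1,x),\qquad s(i,x)=(i,\sigma(i)x).\]
In this section $s_j$ denotes $t^{-j}st^j$. It acts on the fibre over $i$ by $\sigma(i+j)$.

A word in the $s_j^{\pm1}$ in which each index occurs an even number of times acts on every fibre by a translation. So on any disjoint union of such sets, $s$ and $t$ generate an extension of an abelian group by a quotient of $C_2\wr\Z$. This group has derived length at most $3$. The same applies with several generators of the form $s$.

\subsection{Proof of Theorem \ref{t-linear}}

Take $\Lambda=\Z$, and let $a(x)=-x$ and $b(x)=1-x$. Let $X_0$ be given by $N=1$ and $\sigma(0)(x)=x+1$. For $k\ge1$, let $X_k$ be given by $N=2^k$, $\sigma(0)=a$, $\sigma(N/2)=b$, and $\sigma$ trivial elsewhere. Let $G_0$ be the group generated by $s$ and $t$ on $X=\bigsqcup_{k\ge0}X_k$.

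\emph{Growth.} The graph $X_0$ is a line. For $k\ge1$, the $t$-cycles in $X_k$ are indexed by $x\in\Z$. Listed in the order $0,1,-1,2,-2,\dots$, they form a chain. Consecutive cycles are joined at a single position, which is alternately $N/2$ and $0$. Fold the $j$-th cycle, $j\ge0$, onto the interval $[jN/2,(j+1)N/2]$, matching the junctions. This gives a $1$-Lipschitz map $X_k\to\N$ which is at most $2$-to-$1$. Hence $\vol_{G_0,X}(n)\le4n+2$.

\emph{A lamplighter quotient.} A word acting trivially on $X$ has exponent sum zero in $t$, so it is a word in the $s_j^{\pm1}$. For any such word $w$, let $e_j\in\Z/2\Z$ count the occurrences of the index $j$. Since $D(\Z)=\langle a\rangle*\langle b\rangle$, if $w$ acts trivially on $X_k$ then
\begin{equation}\label{e-parity}
\textstyle\sum_{j\equiv i\bmod 2^k}e_j=0\quad\text{for all }i.
\end{equation}
This also holds for $k=0$. If it holds for all $k$, then all the $e_j$ vanish. So $G_0$ maps onto $C_2\wr\Z$, and is not virtually abelian.

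\emph{Orderability.} Let $H_k$ be the group of elements of $\langle s_j:j\in\Z\rangle$ that act trivially on $X_0,\dots,X_{k-1}$. By \eqref{e-parity} for $X_{k-1}$, an element of $H_k$ acts on each fibre of $X_k$ by an even number of reflections, that is, by a translation. Elements of $H_0$ also act on $X_0$ by translations. So $H_k/H_{k+1}$ is free abelian for all $k\ge0$. As $G_0/H_0\simeq\Z$ and $\bigcap H_k=1$, the group $G_0$ has a lexicographic left order.

Finally, $G_0$ is not metabelian, by \cite[Theorem 1]{LBMB22}. \qed

\subsection{Proof of Theorem \ref{t-inverse}}

The class iii) is contained in the class i) by definition. The next lemma shows that i) is contained in ii).

\begin{lem}
If $v=\vol_{G,X}$ is unbounded, there is an admissible function $f$ with $v(n)\le f(n)\le v(7n)$.
\end{lem}

\begin{proof}
We have $v(n)>n$ for all $n$. Let $n\le N$ and $q=\lfloor N/n\rfloor$. In an orbit with more than $n$ points, choose a maximal set $P$ of points at mutual distances greater than $2n$. A ball of radius $6n$ contains at most $v(7n)/n$ points of $P$.

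Cut a geodesic of length at most $N$ into $q$ pieces of length at most $2n$, and approximate the interior division points by points of $P$. This shows that a ball of radius $N$ has at most
\[(v(7n)/n)^{q-1}v(4n)\le n\,(v(7n)/n)^{N/n}\]
points. The bound is obvious in smaller orbits. So $f(n)=n\sup_{N\ge n}(v(N)/N)^{n/N}$ lies between $v(n)$ and $v(7n)$, and $(f(n)/n)^{1/n}$ is non-increasing.

To see that $f(n)\le f(n+1)$, note that the term $N=n$ equals $v(n)\le v(n+1)$, and that each other term increases with $n$.
\end{proof}

Now let $f$ be admissible and put $g(n)=f(n)/n$. After doubling $f$, we may assume that $g\ge2$. For each power of two $N\ge8$, let $k$ be the largest integer with $k\le N/8$ and $k2^k\le g(N)$, and put
\[M=M_N=k2^k,\qquad\eta=\lfloor N/(8k)\rfloor\ge N/(16k).\]
Then $\min(g(N)/4,2^{N/8})\le M\le g(N)$. If $g$ is non-decreasing, take $\Lambda=\Z$. Otherwise take $\Lambda=\Z/3^m\Z$ with $M\le3^m<3M$.

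On $Y_N=\Z/N\Z\times\Lambda$, define $s$ by
\[\sigma(p_j)(x)=2^j-x,\qquad p_j=N/2-j\eta\quad(0\le j\le k),\]
with $\sigma$ trivial elsewhere. Let a third generator $r$ act by $x\mapsto-x$ on the fibre over $0$, and trivially on the other fibres. Let $r$ act trivially on $X$, and let $X'$ be a copy of $X$ with the roles of $r$ and $s$ exchanged. We define $G_f=\langle r,s,t\rangle$ by its action on
\[X_f=X\sqcup X'\sqcup\textstyle\bigsqcup_NY_N.\]

This group maps onto $G_0$, so it is infinite, of derived length exactly $3$. Its action on $X\sqcup X'$ gives a homomorphism to $G_0\times G_0$, whose kernel acts on all fibres by translations. When $\Lambda=\Z$ this kernel is torsion-free abelian, and so $G_f$ is left-orderable. The two lemmas below complete the proof of Theorem \ref{t-inverse}.

\begin{lem}
We have $\vol_{G_f,X_f}\preccurlyeq f$.
\end{lem}

\begin{proof}
Consider a path of length $n$ in $Y_N$, starting at $(i,x)$. The fibre coordinate changes only at the positions $0,p_0,\dots,p_k$. Ignoring consecutive repetitions, the path visits a sequence of at most $1+n/\eta$ of these positions. Each term has two possible values given the previous ones, and its involution is applied an even or an odd number of times. So if $32n\le N$, the ball of radius $n$ has size at most
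\[(2n+1)4^{1+n/\eta}\le12n\,g(N)^{32n/N}\le12n\,g(32n)\le f(32n).\]

Suppose that $32n>N$. If $\Lambda$ is finite, then $|Y_N|\le3NM\le3f(32n)$. If $\Lambda=\Z$, the final fibre coordinate is $\pm x+v$ with $|v|\le2^k(1+n/\eta)\le48Mn/N$. The ball then has at most $288Mn\le9f(32n)$ points, since $g$ is non-decreasing.
\end{proof}

\begin{lem}
Every faithful $G_f$-set $Z$ satisfies $\vol_{G_f,Z}\succcurlyeq f$.
\end{lem}

\begin{proof}
Fix $N$. Let $e_i$ be the permutation of $X_f$ that translates the fibre of $Y_N$ over $i$ by $2$, and fixes all other points. We first show that $e_0\in G_f$, and that
\begin{equation}\label{e-distort}
|e_0^m|\le15N\qquad(0\le m<M).
\end{equation}

Write $m=q2^{k-1}+m'$ with $q<2k$ and $m'<2^{k-1}$. Reading the runs of ones in the binary expansion of $m'$, write $m'=\sum_l(2^{i_l}-2^{j_l})$ with $k>i_1>j_1>i_2>\cdots$. The element
\[w=(s_{p_k}s_{p_{k-1}})^q\textstyle\prod_ls_{p_{i_l}}s_{p_{j_l}}\]
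translates the fibre of $Y_N$ over $0$ by $m$. Its length is at most $N+5k+5k\eta\le3N$.

Put $u=w\,t^{N/2}w^{-1}t^{-N/2}$. This is a word in the $s_j^{\pm1}$ with $-N/4<j\le N/2$. It acts trivially on $X'$, and on $Y_{N'}$ for $N'<N$. It acts trivially on the fibre over $0$ of $Y_{N'}$ for $N'>N$, and translates that of $Y_N$ by $m$. As $r$ acts trivially on $X$, we get $uru^{-1}r^{-1}=e_0^m$. This proves \eqref{e-distort}.

The $e_i=t^ie_0t^{-i}$ generate a normal subgroup $E\simeq\Lambda^N$, which we write additively. Conjugation by $r_i=t^irt^{-i}$ changes the sign of $e_i$ and fixes the other $e_j$. Call $x\in Z$ \emph{good} if its stabiliser $E_x$ contains no $2me_0$ with $0<m<M$. Good points exist, because $Z$ is faithful and the order of $e_0$ is infinite or a power of $3$ that is at least $M$. If $x$ is good, then so is $rx$.

The period of $E_x$ under conjugation by $t$ is a power of two dividing $N$. Choose a good point $x$ for which this period $p$ is maximal. Then $t^p$ normalises both $E_x$ and $E_{rx}$. Hence $r_0^{-1}r_l$ normalises $E_x$ for all $l\in p\Z$.

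Suppose that $N/p\ge4$. We claim that the elements $me_i$, with $0<m<M$ and $i\in p\Z/N\Z$, are distinct modulo $E_x$. Otherwise, after a shift, $me_0-m'e_i\in E_x$ with $i\ne0$. Choose $l\in p\Z/N\Z$ different from $0$ and $i$. Conjugating by $r_0^{-1}r_l$ and subtracting, we get $2me_0\in E_x$, a contradiction.

If $N/p\le2$, we use only the elements $me_0$. In both cases, by \eqref{e-distort}, the orbit $Ex$ has at least $(M-1)N/(2p)$ points within distance $17N$ of $x$. The images of $Ex$ under $1,t,\dots,t^{p-1}$ are disjoint, since their $E$-stabilisers differ. Therefore
\[\vol_{G_f,Z}(18N)\ge NM_N/4\ge\tfrac14\min\bigl(f(N)/4,\,N2^{N/8}\bigr).\]
Since $f(n)\le n\,g(1)^n$, there is a constant $C$ such that the right-hand side is at least $f(n)/16$ whenever $N\ge Cn$.
\end{proof}

\end{document}
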